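# Large negative values in the Dirichlet divisor problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error term in the Dirichlet divisor problem satisfies $\Delta(x)=\Omega_-\big((x\log x)^{1/4}(\log\log x)^{0.0646}\big)$. Hardy found positive values of size $(x\log x)^{1/4}$ in 1916. The best previous result for negative values, due to Corrádi and Kátai (1967), gains less than any positive power of $\log x$ over $x^{1/4}$. We prove the same bound for the error term in the mean square of $\zeta(\frac12+it)$, and its analogue in the ternary divisor problem. All results are unconditional.

## 1. Introduction

Write $\log_j$ for the $j$-fold iterated logarithm, and put
$$\Delta_k(x)=\sum_{n\le x}d_k(n)-\operatorname*{Res}_{s=1}\zeta(s)^k\frac{x^s}{s},\qquad \Delta=\Delta_2,$$
$$E(x)=\int_0^x|\zeta(\tfrac12+it)|^2\,dt-x\Big(\log\frac{x}{2\pi}+2\gamma-1\Big).$$
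Here $f=\Omega_+(g)$ means $\limsup f/g>0$, and $f=\Omega_-(g)$ means $\liminf f/g<0$.

### Previous results

Hardy [5] proved that $\Delta(x)=\Omega_+((x\log x)^{1/4}\log_2x)$, but only that $\Delta(x)=\Omega_-(x^{1/4})$. His first bound was improved by Hafner [2] and, without control of the sign, by Soundararajan [13] and Mahatab [12]. Recently Lamzouri [10] obtained
$$\Delta(x)=\Omega_+\big((x\log x)^{1/4}(\log_2x)^{\frac34(2^{4/3}-1)}\big).$$
Soundararajan's probabilistic model suggests that this is the maximal order of $|\Delta(x)|$, up to a factor $(\log_2x)^{o(1)}$.

Much less was known about negative values. After work of Ingham and Gangadharan, Corrádi and Kátai [1] proved
$$\Delta(x)=\Omega_-\Big(x^{1/4}\exp\big(c(\log_2x)^{1/4}(\log_3x)^{-3/4}\big)\Big).\tag{1}$$
Hafner and Ivić [4] proved the same bound for $E(x)$. To my knowledge neither has been improved. The larger values of $|E(x)|$ found by Lau and Tsang [11] and by Mahatab [12] have undetermined sign.

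Szegő and Walfisz [14] proved $\Delta_k(x)=\Omega_\pm((x\log x)^{(k-1)/2k}(\log_2x)^{k-1})$ for $k\ge4$, but only the $\Omega_+$ half for $k=2,3$. For refinements see [3, 8, 12, 13]. I know of no earlier $\Omega_-$ bound for $\Delta_3$ that gains a positive power of $\log x$ over $x^{1/3}$.

### New results

For $k\in\{2,3\}$ let $\lambda_k$ be the root in $(0,1)$ of
$$\lambda\log k-(1-\lambda+\lambda\log\lambda)=k-2.\tag{2}$$
The left side increases from $-1$ to $\log k$, so the root exists and is unique. Put
$$\beta_k=1-\lambda_k+\lambda_k\log\lambda_k,\qquad \kappa_k=k-2+\frac{k-1}{2k}\beta_k .$$
Then $0<\beta_k<1$, $\kappa_2=0.06469\ldots$ and $\kappa_3=1.0012\ldots$.

**Theorem.** For every $\varepsilon>0$ there is $c>0$ such that, for all large $X$, each of the following inequalities has a solution $x\in[X^{1-\varepsilon},X]$:
$$\Delta(x)\le-c\,(x\log x)^{1/4}(\log_2x)^{\kappa_2}(\log_3x)^{-1},\tag{a}$$
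$$\Delta_3(x)\le-c\,(x\log x)^{1/3}(\log_2x)^{\kappa_3}(\log_3x)^{-5/3},\tag{b}$$
$$E(x)\le-c\,(x\log x)^{1/4}(\log_2x)^{\kappa_2}(\log_3x)^{-1}.\tag{c}$$

Together with [14], this gives both signs in every Piltz divisor problem.

**Corollary.** For every integer $k\ge2$,
$$\liminf_{x\to\infty}\frac{\Delta_k(x)}{(x\log x)^{(k-1)/2k}}=-\infty,\qquad \limsup_{x\to\infty}\frac{\Delta_k(x)}{(x\log x)^{(k-1)/2k}}=+\infty .$$

The powers of $x$ and $\log x$ in the Theorem are conjecturally best possible. The powers of $\log_2x$ are probably not.

### Method

Our choice of kernel is in the spirit of the scheme that Korolev [9] uses for $\log|\zeta(\frac12+it)|$, which builds on work of Selberg, Tsang and Boyarinov. One convolves with a nonnegative analytic kernel that decays rapidly together with its Fourier transform. The kernel is tuned so that its tail suppresses a nearby contribution of the wrong sign. Korolev then forces the sign of the resulting short trigonometric sum by a moment computation. Gaussian smoothing itself is classical in divisor problems. There are two further ingredients.

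The first concerns the Voronoi series near a point where many of its frequencies resonate. Just to the right of such a point lies Hardy's positive peak. Just to the left, the leading term cancels. However, the mean value of $d(n)$ grows, and this leaves a *negative* peak that is smaller by only one logarithm of the length of the series. A suitably displaced Gaussian isolates it (Section 3). With Dirichlet's approximation theorem, this alone would give the exponent $1/4$ of $\log x$.

The second is a dichotomy, which takes us beyond $(x\log x)^{1/4}$ (Sections 4 and 5). If many frequencies are nearly independent, a Riesz product gives large negative values directly. If not, we can make more frequencies resonate than Dirichlet's theorem allows. The use of dissociated sets and Riesz products comes from the theory of Sidon sets (Rudin, Drury, Pisier, Bourgain). Reductions by parity and halving, as in Lemma 3, are familiar from integer programming.

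## 2. The convolution formula

Let $\Delta^*(x)=-\Delta(x)+2\Delta(2x)-\frac12\Delta(4x)$. We treat three cases together:
$$(k,\ b(n),\ D)=(2,\ d(n),\ \Delta),\qquad(3,\ d_3(n),\ \Delta_3),\qquad(2,\ (-1)^nd(n),\ \Delta^*).$$
In each case $|b(n)|=d_k(n)$. Put
$$\theta=\frac{k-1}2,\qquad \alpha=\frac\theta k,\qquad \varphi=\frac{(\theta-1)\pi}2,\qquad \xi_n=n^{1/k},\qquad a_n=b(n)n^{\alpha-1},$$
$$G_Y(t)=\sum_{n\ge1}a_ne^{-(\xi_n/Y)^2}\cos(t\xi_n+\varphi).$$
By partial summation, for $Y\ge2$,
$$\sum_n|a_n|e^{-(\xi_n/Y)^2/2}\ll Y^\theta(\log Y)^{k-1}.\tag{3}$$

Set $d(y)=0$ for non-integral $y$. Writing $n=2^jm$ with $m$ odd, one checks that
$$(-1)^nd(n)=-d(n)+4d(n/2)-2d(n/4).\tag{4}$$
The elementary estimates for $\Delta_2$ and $\Delta_3$ therefore give, in all three cases,
$$\sum_{n\le x}b(n)=\int_0^xp(\log y)\,dy+O(x^{4/5})\qquad(x\ge1).\tag{5}$$
Here $p$ is a real polynomial of degree $k-1$. Its leading coefficient $p_0$ is positive, being $1$, $\frac12$ and $\frac12$ respectively.

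With $x_t=(t/(2\pi k))^k$, define
$$(\mathcal K_Yf)(t)=\sqrt{\pi k}\;x_t^{-\alpha}\int_{-\infty}^\infty f\big(x_te^{2kv/(tY)}\big)e^{-v^2}\,dv .$$

**Lemma 1.** For $t\ge40$ and $Y\ge2$,
$$(\mathcal K_YD)(t)=G_Y(t)+O(t^{-1/10}Y^2).$$

*Proof.* Proposition 4 of [13] states that, for $y,Z\ge2$,
$$\begin{aligned}\frac{Z^{1/k}}{\sqrt\pi}\int_{-\infty}^\infty\Delta_k(y^ke^{u/y})e^{-u^2Z^{2/k}}du
={}&\frac{y^\theta}{\pi\sqrt k}\sum_{n\ge1}\frac{d_k(n)}{n^{1-\alpha}}e^{-\pi^2(n/Z)^{2/k}}\cos(2\pi k\xi_ny+\varphi)\\&+O_\varepsilon(y^{k/2-3/5}Z^{1/2+\varepsilon}).\end{aligned}$$
Taking $y=t/(2\pi k)$ and $Z=(\pi Y)^k$ proves the lemma for $D=\Delta_k$, even for $Y\ge1$.

Now let $k=2$ and $f(x)=\Delta(mx)$ with $m\in\{1,2,4\}$. Then
$$(\mathcal K_Yf)(t)=m^{1/4}(\mathcal K_{Y/\sqrt m}\Delta)(t\sqrt m).$$
Up to the stated error, this is the series $G_Y(t)$ with coefficients $b(n)=m\,d(n/m)$. The case $D=\Delta^*$ follows from (4). ∎

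## 3. The negative peak

**Lemma 2.** There is $c>0$ such that, for all large $Y$ and $3\sqrt{\log_2Y}\le A\le\log Y$,
$$G_Y(-A/Y)\le-c\,(Y/A)^\theta(\log Y)^{k-2}.$$

*Proof.* We have $G_Y(-A/Y)=\sum b(n)f(n)$, where
$$f(x)=x^{\alpha-1}e^{-z^2}\cos(Az-\varphi),\qquad z=x^{1/k}/Y.$$
Note that $f'(x)\ll Ax^{\alpha-2}e^{-z^2/2}$ and $\alpha>1/5$. Partial summation using (5) gives
$$G_Y(-A/Y)=\int_0^\infty p(\log x)f(x)\,dx+O(AY^{\theta-k/5})=kY^\theta I+O(AY^{\theta-k/5}),\tag{6}$$
where
$$I=\operatorname{Re}\Big(e^{-i\varphi}\int_0^\infty z^{\theta-1}p\big(k\log(Yz)\big)e^{-z^2+iAz}\,dz\Big).$$
Using principal branches, move the path to the segment $[0,iA/2]$ followed by the ray $iA/2+[0,\infty)$. The singularity at $0$ is integrable.

On the ray $z=u+iA/2$ we have $-z^2+iAz=-u^2-A^2/4$. By the lower bound on $A$, the ray contributes
$$O\big(e^{-A^2/4}(\log Y)^{k-1}\big)=o\big(A^{-\theta}(\log Y)^{k-2}\big).$$

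On the segment put $z=iy$. Since $e^{-i\varphi}e^{i\pi\theta/2}=i$, its contribution to $I$ is exactly
$$-\int_0^{A/2}y^{\theta-1}\operatorname{Im}p\Big(k\log(Yy)+\frac{ik\pi}2\Big)\,e^{y^2-Ay}\,dy.\tag{7}$$
Here $e^{-Ay}\le e^{y^2-Ay}\le e^{-Ay/2}$, so $\int_0^{A/2}y^{\theta-1}e^{y^2-Ay}dy\asymp A^{-\theta}$.

If $k=2$, the imaginary part in (7) equals $\pi p_0$. If $k=3$, it equals $9\pi p_0\log Y+O(1+|\log y|)$, and the error contributes $O(A^{-1}\log A)=o(A^{-1}\log Y)$. In both cases $-I\gg A^{-\theta}(\log Y)^{k-2}$. The error term in (6) is negligible. ∎

## 4. Sets with no large dissociated subset

Let $\mathcal Q$ be a finite set of positive integers. For $\mathbf x\in\mathbb Z^{\mathcal Q}$ write
$$\langle\mathbf x\rangle=\sum_qx_q\xi_q,\qquad|\mathbf x|=\sum_q|x_q|.$$
Call $S\subset\mathcal Q$ *$\delta$-dissociated* if $|\langle\mathbf s\rangle|\ge\delta$ for every nonzero $\mathbf s\in\{0,\pm1\}^S$.

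**Lemma 3.** Let $H,N,r$ be positive integers with $r\le N$ and $\#\mathcal Q\le N$. Suppose that $\mathcal Q$ has no $\delta$-dissociated subset of size $r$. Let $J$ be the least integer with $2^J\ge HN/r$. Then there is a set of at most $(2eN/r)^{r(J+1)}$ real numbers such that every $\langle\mathbf x\rangle$ with $\mathbf x\in\{0,\dots,H\}^{\mathcal Q}$ lies within $2^JN\delta$ of one of them.

*Proof.* Let $\mathbf x$ be any vector of nonnegative integers. If it has at least $r$ odd coordinates, there is a nonzero vector $\mathbf s$ with entries $0,\pm1$, supported on those coordinates, with $|\langle\mathbf s\rangle|<\delta$. Changing its sign if necessary, assume $\sum s_q\le0$. Then $\mathbf x+\mathbf s$ is nonnegative, has fewer odd coordinates, and satisfies $|\mathbf x+\mathbf s|\le|\mathbf x|$.

After at most $N$ such steps we reach a vector $\mathbf y+2\mathbf x'$, where $\mathbf y\in\{0,1\}^{\mathcal Q}$ and $\mathbf x'$ is a nonnegative integer vector, with
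$$|\mathbf y|<r,\qquad|\mathbf x'|\le|\mathbf x|/2,\qquad\big|\langle\mathbf x\rangle-\langle\mathbf y\rangle-2\langle\mathbf x'\rangle\big|\le N\delta.$$

Start from $|\mathbf x|\le HN$ and apply this reduction $J$ times, each time to the new $\mathbf x'$. We find that $\langle\mathbf x\rangle$ is within $2^JN\delta$ of $\sum_{j=0}^J2^j\langle\mathbf y_j\rangle$, where each $\mathbf y_j$ is a nonnegative integer vector with $|\mathbf y_j|\le r$. There are at most $\binom{N+r}r\le(2eN/r)^r$ choices for each $\mathbf y_j$. ∎

## 5. Negative values of the smoothed series

Fix $0<\eta<1/20$ and let $T$ be large. Constants may now depend on $\eta$. Write
$$L=\log_2T,\qquad\ell=\log_3T,\qquad V=(\log T)^\alpha L^{\kappa_k}\ell^{-\theta-2\alpha}.$$

**Proposition 4.** There is $c>0$ with the following property. For all large $T$ there is $Y\in[2,\log T]$ such that $G_Y(t)\le-cV$ on a subset of $[-1,2T]$ of measure at least $T^{1-\eta}$.

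The proof occupies the rest of this section. Write $\lambda=\lambda_k$ and $\beta=\beta_k$, and let $\omega(n)$ be the number of distinct prime factors of $n$. We use the standard estimate [15, Chapter II.6]
$$\sum_{n\le x}\lambda^{\omega(n)}\le C_0\,x(\log x)^{\lambda-1}\qquad(x\ge2),\tag{8}$$
where $C_0\ge1$ is a constant. For a small $c_1=c_1(\eta)\in(0,1)$, chosen in Case 2, put
$$r=\Big\lfloor\frac{c_1\log T}{\ell^2}\Big\rfloor,\qquad N=\Big\lfloor\frac{rL^\beta}{2C_0}\Big\rfloor,\qquad\delta=\frac{40N}T.$$
For large $T$,
$$\log T\le N\le L\log T,\qquad1\le N/r\le L,\qquad V\asymp N^\alpha L^{k-2}\ell^{-\theta}.\tag{9}$$

Let $\mathcal Q$ be the set of $k$-th-power-free integers in $[1,N]$. By Besicovitch's theorem, the numbers $\xi_q$, with $q$ running over all $k$-th-power-free positive integers, are linearly independent over $\mathbb Q$.

### Case 1: $\mathcal Q$ has a $\delta$-dissociated subset $S$ of size $r$

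**Step 1: $S$ has large weight.** By (8), the number of $n\le N$ with $\omega(n)\le\lambda\ell$ is at most
$$\lambda^{-\lambda\ell}C_0NL^{\lambda-1}=C_0NL^{-\beta}\le r/2.$$
So at least $r/2$ elements $q\in S$ satisfy $d_k(q)\ge k^{\omega(q)}\ge L^{\lambda\log k}$. By (2) and (9),
$$\sum_{q\in S}|a_q|\ge\frac r2L^{\lambda\log k}N^{\alpha-1}\gg N^\alpha L^{\lambda\log k-\beta}=N^\alpha L^{k-2}\gg V.\tag{10}$$

**Step 2: approximate representations of a frequency.** For $n\le N^2$ let
$$\mathcal R_n=\{\mathbf s\in\{0,\pm1\}^S:\ |\langle\mathbf s\rangle-\xi_n|<\delta/2\}.$$
We claim:

1. $\sum_{\mathbf s\in\mathcal R_n}2^{-|\mathbf s|}\le2$.
2. If $\mathbf s\in\mathcal R_n$ and $|\mathbf s|\le L/2$, then $n\in S$ and $\mathbf s$ is the unit vector at $n$.

For claim 1, let $\Phi\ge0$ be the Fejér kernel with $\int\Phi(t)e^{iut}dt=\max(0,1-|u|/\delta)$. Put
$$R_1(t)=\prod_{q\in S}(1+\cos t\xi_q)=\sum_{\mathbf s}2^{-|\mathbf s|}e^{it\langle\mathbf s\rangle}\ge0.$$
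Dissociativity gives $\int\Phi R_1=1$. Therefore
$$\frac12\sum_{\mathbf s\in\mathcal R_n}2^{-|\mathbf s|}\le\int\Phi(t)R_1(t)e^{-it\xi_n}\,dt\le1.$$

For claim 2, the number $\langle\mathbf s\rangle-\xi_n$ is an algebraic integer of degree at most $k^{L/2+1}\le3(\log T)^{0.55}$. Its conjugates have modulus at most $(L/2+1)N\le N^2$. If it were nonzero, its norm would have modulus at least $1$, and so
$$|\langle\mathbf s\rangle-\xi_n|\ge\exp\big(-6(\log T)^{0.55}\log N\big)>\delta.$$
Hence $\langle\mathbf s\rangle=\xi_n$. Write $n=m^kq$ with $q$ free of $k$-th powers, so that $\xi_n=m\xi_q$. Linear independence forces $m=1$ and gives the claim.

**Step 3: a Riesz product.** Put $w=e^{-4}$ and
$$R(t)=\prod_{q\in S}\big(1-w\operatorname{sgn}(a_q)\cos(t\xi_q+\varphi)\big)=\sum_{\mathbf s\in\{0,\pm1\}^S}R_{\mathbf s}e^{it\langle\mathbf s\rangle}.$$
Then $0\le R\le2^r$, $|R_{\mathbf s}|=(w/2)^{|\mathbf s|}$ and $\sum|R_{\mathbf s}|\le2^N$.

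Let $\tau=T+U_1+\dots+U_N$, where the $U_j$ are independent and uniform on $[0,T/N]$. Then $\tau\in[T,2T]$, its density is at most $N/T$, and
$$|\mathbb Ee^{iu\tau}|\le\Big(\frac{2N}{T|u|}\Big)^N\le10^{-N}\qquad(|u|\ge\delta/2).$$
In particular $\mathbb ER(\tau)=1+O(5^{-N})$. For $n\le N^2$ we have
$$\mathbb E\big[R(\tau)\cos(\tau\xi_n+\varphi)\big]=\operatorname{Re}\Big(e^{-i\varphi}\sum_{\mathbf s}R_{\mathbf s}\,\mathbb Ee^{i\tau(\langle\mathbf s\rangle-\xi_n)}\Big).$$
We split this sum into three parts.

- The terms with $\mathbf s\notin\mathcal R_n$ contribute $O(5^{-N})$.
- By claim 1, the terms with $\mathbf s\in\mathcal R_n$ and $|\mathbf s|>L/2$ contribute at most $2w^{L/2}=2(\log T)^{-2}$ in modulus.
- By claim 2, the remaining terms contribute $-\frac w2\operatorname{sgn}(a_n)$ if $n\in S$, and nothing otherwise.

Take $Y=N^{1/k}$. By (3), the absolute values of the coefficients of $G_Y$ have sum at most $\log T$, and those with $n>N^2$ have sum $o(1)$. Thus
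$$\mathbb E[R(\tau)G_Y(\tau)]=-B+o(1),\qquad B=\frac w2\sum_{q\in S}|a_q|e^{-(\xi_q/Y)^2}.$$
By (10), $B\gg V$.

Let $\mathcal E=\{t\in[T,2T]:G_Y(t)\le-B/2\}$. Since $|G_Y|\le\log T$,
$$-B+o(1)\ge-\frac B2\,\mathbb ER(\tau)-2^r(\log T)\frac NT\operatorname{meas}\mathcal E.$$
As $r=o(\log T)$, we obtain $\operatorname{meas}\mathcal E\ge T^{1-\eta}$. This settles Case 1.

### Case 2: $\mathcal Q$ has no $\delta$-dissociated subset of size $r$

**Step 1: many almost periods.** Apply Lemma 3 with $H=\lceil L^{80}\rceil$. By (9), $2^J\le L^{82}$. Hence the numbers $\langle\mathbf x\rangle$, for $\mathbf x\in\{0,\dots,H\}^{\mathcal Q}$, can be covered by $M$ intervals of length $1/T$, where
$$M\le(2eN/r)^{r(J+1)}\big(80\cdot2^JN^2+1\big)\le\exp(Cr\ell^2)(\log T)^3$$
and $C$ is absolute. Choose $c_1$ with $Cc_1\le\eta/2$. Then $8M\le T^\eta$.

Let $Z=\sum_{q\in\mathcal Q}X_q\xi_q$, where the $X_q$ are independent binomial variables with parameters $H$ and $\frac12$. Let $Z'$ be an independent copy of $Z$. By Cauchy–Schwarz, $\mathbb P(|Z-Z'|\le1/T)\ge1/M$. Put
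$$W(t)=\prod_{q\in\mathcal Q}\cos^{2H}(t\xi_q/2)=\mathbb Ee^{it(Z-Z')}.$$
Then
$$2\int_0^TW(t)\,dt\ge\int_{-T}^T\Big(1-\frac{|t|}T\Big)W(t)\,dt=T\,\mathbb E\Big(\frac{\sin(T(Z-Z')/2)}{T(Z-Z')/2}\Big)^2\ge\frac T{2M}.$$
Since $0\le W\le1$, the set $\mathcal P=\{t\in[0,T]:W(t)\ge1/(8M)\}$ has measure at least $T/(8M)\ge T^{1-\eta}$.

Fix $t\in\mathcal P$ and put $\sigma_q=|\sin(t\xi_q/2)|$. From $\cos^2y\le e^{-\sin^2y}$ and (9) we get
$$\sum_{q\in\mathcal Q}\sigma_q^2\le\frac{\log(8M)}H\le NL^{-80}.\tag{11}$$

**Step 2: translating the peak.** If $n=m^kq\le N$ with $q\in\mathcal Q$, then
$$|e^{it\xi_n}-1|\le2\min(1,m\sigma_q)\le2(m\sigma_q)^{1/4}.$$
Also $d_k(n)\le d_k(m^k)d_k(q)$, and $\sum_md_k(m^k)m^{1/4-(k+1)/2}$ converges. Hölder's inequality now gives
$$\begin{aligned}\sum_{n\le N}|a_n||e^{it\xi_n}-1|&\ll\sum_{q\in\mathcal Q}d_k(q)q^{\alpha-1}\sigma_q^{1/4}\\&\le\Big(\sum_{q\le N}d_k(q)^2q^{8(\alpha-1)/7}\Big)^{7/8}\Big(\sum_{q\in\mathcal Q}\sigma_q^2\Big)^{1/8}\ll N^\alpha L^{-3}.\end{aligned}\tag{12}$$
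The last step uses (11), the bound $\sum_{n\le x}d_k(n)^2\ll x(\log2x)^8$, and $8(1-\alpha)/7<1$.

Take $A=4\sqrt\ell$ and $Y=N^{1/k}/A$. For $n>N$ we have $\xi_n/Y>A$. So (3) gives
$$\sum_{n>N}|a_n|e^{-(\xi_n/Y)^2}\ll e^{-A^2/2}Y^\theta L^2\ll N^\alpha L^{-6}.$$
Together with (12), this shows that
$$G_Y(t-A/Y)=G_Y(-A/Y)+O(N^\alpha L^{-3})\qquad(t\in\mathcal P).$$

Lemma 2 applies, and
$$(Y/A)^\theta(\log Y)^{k-2}\asymp N^\alpha\ell^{-\theta}L^{k-2}\asymp V.$$
Hence $G_Y\le-cV$ on the translate $\mathcal P-A/Y\subset[-1,T]$. This settles Case 2 and proves Proposition 4. ∎

## 6. Proof of the Theorem

Take $T=X^{1/k}$ and $0<\eta<\min(\varepsilon/3,1/20)$. Remove $[-1,T^{1-2\eta}]$ from the set in Proposition 4 and apply Lemma 1. We obtain $Y\in[2,\log T]$ and a set $\mathcal F\subset[T^{1-2\eta},2T]$, of measure at least $T^{9/10}$, such that
$$(\mathcal K_YD)(t)\le-cV/2\qquad(t\in\mathcal F).\tag{13}$$

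Suppose that $f(x)\ll1+x^2$ for $x>0$, and let $t\in\mathcal F$. The range $|v|>\log T$ contributes $o(1)$ to $(\mathcal K_Yf)(t)$. For $|v|\le\log T$, the point
$$x=x_te^{2kv/(tY)}=(1+o(1))x_t$$
lies in $[X^{1-\varepsilon},X]$. Since the kernel is positive, we have the implication
$$-(\mathcal K_Yf)(t)\gg V\quad\Longrightarrow\quad-f(x)\gg x^\alpha V\ \text{ for some }x\in[X^{1-\varepsilon},X].\tag{14}$$
For the point $x$ so obtained,
$$V\asymp(\log x)^\alpha(\log_2x)^{\kappa_k}(\log_3x)^{-\theta-2\alpha}.$$
The exponent $\theta+2\alpha$ is $1$ for $k=2$ and $5/3$ for $k=3$. Taking $f=D=\Delta_k$ proves (a) and (b).

For (c), take $k=2$ and $D=\Delta^*$, and put
$$h(x)=\frac{E(2\pi x)}{2\pi}-\Delta^*(x).$$
A theorem of Jutila [7], sharpened to an asymptotic formula by Ivić [6], states that
$$\int_0^Uh(x)^2\,dx\ll U^{4/3}(\log U)^3\qquad(U\ge2).$$
For fixed $|v|\le\log T$, the map $t\mapsto x=x_te^{4v/(tY)}$ is increasing on $[T^{1-2\eta},2T]$, with $dx/dt\asymp x^{1/2}$. Changing variables and applying Cauchy–Schwarz on dyadic intervals, we get
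$$\int_{\mathcal F}x_t^{-1/4}\big|h(x_te^{4v/(tY)})\big|\,dt\ll\int_1^{T^2}|h(x)|x^{-3/4}\,dx\ll T^{5/6}(\log T)^2.$$

Since $5/6<9/10$, the mean of $|\mathcal K_Yh|$ over $\mathcal F$ is $o(1)$. So some $t\in\mathcal F$ has $|(\mathcal K_Yh)(t)|\le1$. By (13), the hypothesis of (14) holds at this $t$ for $f(x)=E(2\pi x)/(2\pi)$. Applying this with $X/(2\pi)$ in place of $X$ proves (c). ∎

**Remark.** The argument does not improve the analogue of (1) for positive values in the Gauss circle problem. There the polynomial $p$ is constant, so the integral (7) vanishes.
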